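# Conjugate-symplectic motives of analytic rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho$ be an irreducible, mildly ramified, conjugate-symplectic automorphic Galois representation of a CM field, of even dimension and minimal regular Hodge–Tate type. We show that a simple central zero of the *complex* $L$-function of $\rho$ forces its Bloch–Kato Selmer group to be a line, spanned by a special cycle. The result is conditional on the Mumford–Tate conjecture for one mixed motive, and on the expected description of the cohomology of unitary Shimura varieties. It holds at every prime $p$. It requires no injectivity of Abel–Jacobi maps, no modularity of generating series, no ordinarity and no large image.

## 1. Introduction

For an elliptic curve, the theorem of Gross–Zagier [GZ] produces a point of nonzero height, and that of Kolyvagin [Kol] starts from a nonzero Selmer class. The Mordell–Weil theorem joins the two. For cycles of higher codimension this link is missing: a cycle of nonzero height is not known to have a nonzero $p$-adic Abel–Jacobi class.

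This is why the rank-one theorem that Disegni deduces from his Euler system [Dis] concerns the $p$-adic $L$-function, although Li and Liu [LL, LL2] have a height formula for the complex one. So far the link has been supplied by assuming that Abel–Jacobi maps are injective on Chow groups.

We derive the link instead from the Mumford–Tate conjecture, which compares two realisations and asserts nothing about the existence of cycles or rational equivalences. We then give a self-contained descent that needs only irreducibility. We do not obtain the complex rank-one theorem unconditionally.

### 1.1. Main result

Let $E/F$ be a CM extension, let $c\in G_F$ be a complex conjugation, and write $g^c=cgc^{-1}$. Let $n=2r$. Let $\pi$ be a cuspidal representation of the quasisplit group $\mathrm U(r,r)$ over $F$, subject to the following conditions.

1. The extension $E/F$ and the representation $\pi$ satisfy [LL2, Assumption 1.3]. In particular $F\ne\mathbf Q$, the $2$-adic places split in $E$, and $\pi_\infty$ is the holomorphic discrete series with trivial infinitesimal character. The representation is spherical at ramified places, and unramified or almost unramified at inert places.
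2. The base change $\Pi$ of $\pi$ to $\mathrm{GL}_n(\mathbf A_E)$ is cuspidal, with root number $-1$.

Fix a prime $p$ and an isomorphism $\iota\colon\mathbf C\cong\overline{\mathbf Q}_p$. Let $\rho\colon G_E\to\mathrm{GL}_n(\overline{\mathbf Q}_p)$ be the associated representation, normalised by $L(\rho,s)=L(\Pi,s+1/2)$. It is de Rham, pure of weight $-1$ at all finite places [Car], and satisfies $\rho^c\cong\rho^*(1)$.

**Hypothesis 1.1** (Mumford–Tate conjecture for mixed motives). *Let $N$ be a finite direct sum of objects $H^i(Y,Z)(j)$, where $Y$ is a variety over $E$ and $Z\subset Y$ is closed. For every prime $\ell$ and every embedding $\tau\colon\overline E\to\mathbf C$, the identity component of the Zariski closure of $G_E$ in $\mathrm{GL}(N_\ell)$ is the base change to $\mathbf Q_\ell$ of the Mumford–Tate group of the mixed Hodge structure $N_\tau$.*

As in [Dis] and [LL], we also assume a description of part of the cohomology of unitary Shimura varieties, Hypothesis 2.1 below.

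**Theorem A.** *Assume Hypotheses 1.1 and 2.1. For every $p$ and $\iota$ such that $\rho$ is irreducible,*
$$\operatorname{ord}_{s=0}L(\rho,s)=1\quad\Longrightarrow\quad\dim_{\overline{\mathbf Q}_p}H^1_f(E,\rho)=1,$$
*and in that case $H^1_f(E,\rho)$ is spanned by the class of a special cycle.*

The proof combines the height formula with two results. The first is a substitute for the Mordell–Weil theorem. Beilinson's height pairing and its domain $\mathrm{Ch}^r(X)^{\langle\ell\rangle}$ are recalled in §2.1.

**Theorem B.** *Assume Hypothesis 1.1. Let $X$ be a smooth projective variety of dimension $2r-1$ over $E$.*

1. *Let $z_1,\dots,z_k$ be homologically trivial cycles of codimension $r$. The $\mathbf Q_p$-linear relations among their $p$-adic Abel–Jacobi classes are spanned by the $\mathbf Q$-linear relations among their complex Abel–Jacobi classes.*
2. *Let $z,z'\in\mathrm{Ch}^r(X)^{\langle\ell\rangle}\otimes\overline{\mathbf Q}$. If the $p$-adic Abel–Jacobi class of $z$ vanishes for one prime $p$ and one embedding $\overline{\mathbf Q}\to\overline{\mathbf Q}_p$, then $\langle z,z'\rangle=0$.*

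The second is a substitute for Kolyvagin's theorem. It does not use Hypothesis 1.1.

**Theorem C.** *Assume Hypothesis 2.1 and that $\rho$ is irreducible. If a special cycle has a nonzero class in $H^1_f(E,\rho)$, then that class spans $H^1_f(E,\rho)$.*

**Example 1.2.** Suppose that $E/F$ is as in condition 1, that $E$ contains an imaginary quadratic field, and that $r\ge3$ and $[F:\mathbf Q]$ are odd. Let $A/F$ be an elliptic curve without complex multiplication,tha has good reduction at the places not split in $E$ and for which $\mathrm{Sym}^{2r-1}A$ is automorphic. Conditions 1 and 2 hold by [LL2, Example 1.10], and irreducibility holds by Serre's open image theorem. Under our two hypotheses, a simple zero of $L(\mathrm{Sym}^{2r-1}A_E,s)$ at $s=r$ therefore gives
$$\dim H^1_f\big(E,\mathrm{Sym}^{2r-1}V_pA(1-r)\big)=1$$
for every $p$. This includes $p=2$, the supersingular primes and the primes of bad reduction.

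**Remark 1.3.** The closest earlier statement is [Dis2, Theorem A]. It reaches the conclusion of Theorem A for $p$ unramified in $E$ and $\rho$ crystalline with large image. Besides the cohomological hypothesis, it assumes modularity of Kudla's series (on which see [Rau]) and injectivity of Abel–Jacobi maps. It also relies on the theory of Jetchev–Nekovář–Skinner. We do not claim that Hypothesis 1.1 is formally weaker than that injectivity.

Part 1 of Theorem B is formal, in the spirit of [Jan]. Part 2 is the part that heights require. For $1$-motives, Hypothesis 1.1 was reduced to the case of abelian varieties by Jossen [Jos].

### 1.2. Idea of the proof

The height of two cycles is computed by a mixed motive with graded pieces $\mathbf Q(1)$, $H^{2r-1}(X)(r)$ and $\mathbf Q$; see [Hai, Sch]. If the first cycle has trivial Abel–Jacobi class, each realisation of this motive contains an extension of $\mathbf Q$ by $\mathbf Q(1)$. We compare these extensions with the Kummer motives of $S$-units, and find that they all come from one element of $E^\times\otimes\mathbf Q$. The height then vanishes by the product formula.

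For the descent, we show that a special class $x$ is a norm from tamely ramified ring class fields, up to an Euler factor. Our test function is a simplified form of the one in [Dis, §3.2]. Norms are orthogonal to all Selmer classes $y$ under the corresponding tame height pairings. This principle goes back to Mazur–Tate [MT], and its higher-order form to Bertolini–Darmon [BD].

We apply it at primes where Frobenius has *no* fixed vector, and we move Frobenius by commutators. This yields the identity
$$\langle y(\sigma^c),x(\tau^c)\rangle=\langle y(\tau),x(\sigma)\rangle,\tag{1.1}$$
which forces $y$ to be proportional to the conjugate of $x$. As in [Nek], we work modulo $p^N$ with errors independent of $N$.

In §2 we reduce Theorems A and C to Theorem B and to two propositions marked with an arrow. These are proved in §§3–5.

## 2. Special cycles and their Selmer classes

### 2.1. Setup

**Shimura varieties.** Let $\mathbf V$ be the incoherent hermitian space of rank $n$ attached to $\pi$ in [LL2, §1.1], and let $\mathrm H$ be its unitary group. For a neat level $K$, let $X=X_K$ be the Shimura variety. It is smooth and projective of dimension $2r-1$ over $E$.

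Let $\mathbf T$ be the Hecke algebra over $\overline{\mathbf Q}\subset\mathbf C$ at the split places outside a sufficiently large finite set. Let $\chi\colon\mathbf T\to\overline{\mathbf Q}$ be the character given by $\pi$, with kernel $\mathfrak m$. By Matsushima's formula, $\mathbf T$ acts semisimply on cohomology. Fix $t_0\in\mathbf T\setminus\mathfrak m$ acting on $H^*(X(\mathbf C),\overline{\mathbf Q})$ as the projector onto the $\mathfrak m$-part.

**Hypothesis 2.1.** *Hypothesis 6.6 of [LL] holds for $\pi$. Moreover, for every $K$, the space $H^i(X_{\overline E},\overline{\mathbf Q}_p(r))_{\mathfrak m}$ vanishes for $i\neq2r-1$ and is a direct sum of copies of $\rho$ for $i=2r-1$.*

Other conventions give $\rho^c$ in place of $\rho$. This makes no difference, since conjugation by $c$ identifies the two Selmer groups.

**Selmer classes.** Let $f\colon H^{2r-1}(X_{\overline E},\overline{\mathbf Q}_p(r))\to\rho$ be a $G_E$-map factoring through the $\mathfrak m$-part. For a finite extension $E'/E$ and $Z\in\mathrm{Ch}^r(X_{E'})$, put
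$$Z_f:=f_*\mathrm{AJ}(t_0Z)\in H^1(E',\rho).$$
This class lies in $H^1_f(E',\rho)$. Indeed it is locally in $H^1_g$ above $p$ by [NN]. Purity gives $H^1_g=H^1_f$ there, and the vanishing of the local $H^1$ elsewhere.

Choose a finite extension $L/\mathbf Q_p$, with ring of integers $\mathcal O$, over which $\rho$, $f$, $t_0$ and the Hecke eigenvalues are defined. Let $V$ be the model of $\rho$ over $L$. A nonzero multiple of $t_0$ is integral and kills $H^{2r}(X_{\overline E},\mathcal O(r))$. Hence, for a single stable lattice $T\subset V$, the construction gives maps
$$\mathrm{Ch}^r(X_{E'})\to H^1_f(E',T)$$
for all $E'$. Here and below, $H^1_f(-,T)$ is the inverse image of $H^1_f(-,V)$. These maps commute with traces, and a double coset operator $t\in\mathbf T$ acts on their images by $\chi(t)$.

**Heights.** Let $\ell$ be a prime above which $X$ has smooth projective reduction. Let $\mathrm{Ch}^r(X)^{\langle\ell\rangle}\subset\mathrm{Ch}^r(X)_{\mathbf Q}$ consist of the cycles whose class in $H^{2r}(X_{E_u},\mathbf Q_\ell(r))$ vanishes for all finite $u\nmid\ell$. Such cycles are homologically trivial. Beilinson's pairing on this space takes values in $\mathbf R\otimes_{\mathbf Q}\mathbf Q_\ell$; see [Bei, LL]. We extend it bilinearly to cycles with algebraic coefficients.

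### 2.2. Special cycles over ring class fields

Let $\mathrm U$ be the norm-one torus of $E/F$, and let $\Gamma=\mathrm U(F)\backslash\mathrm U(\mathbf A^\infty)$. Class field theory and the map $a\mapsto a/a^c$ make $\Gamma$ a quotient of $G_E$, on which $c$ acts by inversion. A finite quotient $\Delta$ of $\Gamma$ corresponds to a field $E_\Delta$. We let $\mathrm H(\mathbf A^\infty)$ act on $\Delta$ through the determinant.

Fix a totally positive definite hermitian matrix $m\in\mathrm M_r(E)$, and put
$$\Omega=\{\xi\in\mathbf V(\mathbf A^\infty)^r:((\xi_i,\xi_j))_{ij}=m\}.$$
The stabiliser of a point of $\Omega$ is an adelic unitary group in $r$ variables. The stabiliser in $K$ of a point of $\Omega\times\Delta$ is a level for that group. The corresponding Shimura variety maps to $X\times\operatorname{Spec}E_\Delta$, by inclusion and determinant. Pushing forward its fundamental class, one $K$-orbit at a time, defines
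$$Z_\Delta\colon C_c(\Omega\times\Delta,\mathbf Z)^K\to\mathrm{Ch}^r(X_{E_\Delta}).$$

For trivial $\Delta$ we write $Z(\phi)$. These are Kudla's cycles [Kud], and they are the *special cycles* of this paper. We denote their $\overline{\mathbf Q}$-span, as $m$ varies, by $\mathrm{SCh}$. For general $\Delta$ we obtain, up to normalisation, the cycles of [Dis, §2.2].

The map $Z_\Delta$ commutes with Hecke operators and with $\Delta$. For a quotient $\Delta\to\Delta'$, the trace of cycles corresponds to summation of functions along the fibres. Indeed, on a $K$-orbit both operations multiply by the index of one stabiliser in the other.

**Theorem 2.2** (Li–Liu). *Assume Hypothesis 2.1 and $L'(\Pi,1/2)\neq0$. There are $K$ and $\ell$ with the following property. For every $t\in\mathbf T\setminus\mathfrak m$, there are $z,z'\in\mathrm{Ch}^r(X)^{\langle\ell\rangle}\otimes\overline{\mathbf Q}$ with $z\in t\cdot\mathrm{SCh}$ and $\langle z,z'\rangle\ne0$.*

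This is the form in which [LL2, Theorem 1.4] is proved, following [LL, Theorem 1.5]; see "Strategy and structure" in the introduction of [LL]. The two cycles are translates of special cycles by Hecke operators outside $\mathfrak m$. That proof does not use modularity.

### 2.3. Reduction of the theorems

Suppose that $x=Z(\phi)_f\in H^1_f(E,T)$ has nonzero image in $H^1(E,V)$. Choose a finite set $S$ of finite places of $F$ such that:

- $S$ contains the places above $p$, the places ramified in $E$, the places below bad reduction of $X$, and the split places omitted from $\mathbf T$;
- for $v\notin S$, the matrix $m$ is integral, $K_v$ is the stabiliser of a self-dual lattice, and $\phi$ has as a factor the characteristic function $\phi_v^\circ$ of the $r$-tuples in that lattice;
- $\operatorname{Pic}\mathcal O_{E,S}=0$, and $\Gamma$ is generated by $\mathrm U(F_S)$ and $\prod_{v\notin S}\mathrm U(\mathcal O_v)$.

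Let $N\ge1$, and let $v\notin S$ be split, with residue field $k_v$ of order $q_v$. A *tame character of conductor $v$* is a surjection
$$\lambda_v\colon\Gamma\to\mathbf Z/p^N$$
that kills $\mathrm U(F_S)$ and all $\mathrm U(\mathcal O_u)$ with $u\notin S\cup\{v\}$. It is determined by its restriction to $\mathrm U(\mathcal O_v)$, which is surjective and factors through $k_v^\times$. So if it exists, it is unique up to a unit and $q_v\equiv1\bmod p^N$. We fix one whenever it exists.

For a finite set $\mathfrak n$ of such places, these characters cut out an extension $E_{\mathfrak n}/E$ with group $\Delta_{\mathfrak n}=(\mathbf Z/p^N)^{\mathfrak n}$. The places above $S$ split completely in it.

**Proposition$^\to$ 2.3** (Norm relations). *For every $N$ there are classes $x_{\mathfrak n}\in H^1_f(E_{\mathfrak n},T)$, unramified outside $S$, such that $x_\emptyset=x$ and*
$$\operatorname{cor}x_{\mathfrak n\cup\{v\}}=P_v\,x_{\mathfrak n}\qquad(v\notin\mathfrak n).$$
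*Here $P_v\in\mathcal O[\Delta_{\mathfrak n}]$ has augmentation congruent to $\det(1-\mathrm{Fr}_w^{\pm1}\mid V)$ modulo $p^N$, for a place $w\mid v$.*

**Proposition$^\to$ 2.4** (Descent). *If $\rho$ is irreducible, the existence of these classes implies that $H^1_f(E,V)=Lx$.*

The two propositions prove Theorem C.

*Proof of Theorem A, assuming Theorems B and C.* Apply Theorem 2.2 with $t=t_0^2$. We get $z=t_0^2Z$, with $Z\in\mathrm{SCh}$, and $z'$ such that $\langle z,z'\rangle\neq0$. By Theorem B,
$$0\ne\mathrm{AJ}(z)=t_0\,\mathrm{AJ}(t_0Z).$$
This class lies in the cohomology of the $\mathfrak m$-part, which is a sum of copies of $\rho$. Hence $Z_f\neq0$ for one of the projections $f$. By linearity, $Z(\phi)_f\neq0$ for some $m$ and $\phi$. Now apply Theorem C. ∎

## 3. Local study

### 3.1. The test function

Let $v\notin S$ carry a tame character, and let $\varpi$ be a uniformiser. Write $\mathbf V_v=W\oplus W^\vee$, so that $\mathrm H(F_v)=\mathrm{GL}(W)$ and $K_v=\mathrm{GL}(\Lambda)$ for a lattice $\Lambda\subset W$.

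A point of $\Omega_v$ is a pair of linear maps
$$a\colon F_v^r\to W,\qquad b\colon W\to F_v^r,$$
where $ba$ is a prescribed integral matrix. The function $\phi_v^\circ$ is the characteristic function of the conditions $a(\mathcal O_v^r)\subset\Lambda$ and $b(\Lambda)\subset\mathcal O_v^r$.

Let $t_{v,i}$ be the Hecke operator that sums over the lattices $\varpi\Lambda\subset\Lambda'\subset\Lambda$ of colength $i$. Put
$$\phi_v^\bullet=\sum_{i=0}^n(-1)^it_{v,i}\phi_v^\circ .$$

**Lemma 3.1.** *For $\xi\in\Omega_v$, either $q_v-1$ divides $\phi_v^\bullet(\xi)$, or every element of $K_v$ fixing $\xi$ has determinant $1$ modulo $\varpi$.*

*Proof.* Let $\xi=(a,b)$. The value $\phi_v^\bullet(\xi)$ is zero unless $a(\mathcal O_v^r)\subset\Lambda$ and $\varpi b(\Lambda)\subset\mathcal O_v^r$, so assume these inclusions.

Let $A\subset\Lambda/\varpi\Lambda$ be the image of the reduction of $a$. Let $B$ be the kernel of the reduction of $\varpi b$. Since $ba$ is integral, $A\subset B$. The lattices that contribute correspond to the subspaces between $A$ and $B$. Gaussian binomial coefficients are congruent to ordinary ones modulo $q_v-1$, so
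$$\phi_v^\bullet(\xi)=\sum_{A\subset U\subset B}(-1)^{\operatorname{codim}U}\equiv\pm\sum_j(-1)^j\binom{\dim B/A}{j}\pmod{q_v-1}.$$
If $A\ne B$, the last sum vanishes. If $A=B$, an element fixing $\xi$ acts trivially on $A$ and on $(\Lambda/\varpi\Lambda)/A$, so its reduction is unipotent. ∎

**Lemma 3.2.** *Let $K_v$ act on $\mathbf Z/p^N$ by translation through $\lambda_v\circ\det$. There is a $K_v$-invariant $\psi_v\in C_c(\Omega_v\times\mathbf Z/p^N,\mathbf Z)$ with $\sum_j\psi_v(\xi,j)=\phi_v^\bullet(\xi)$.*

*Proof.* Work over one orbit $K_v\xi$. In the first case of Lemma 3.1, take the constant $\phi_v^\bullet(\xi)/p^N$. In the second case, the orbit of $(\xi,0)$ maps bijectively onto $K_v\xi$. Take $\phi_v^\bullet(\xi)$ times its characteristic function. ∎

### 3.2. Proof of Proposition 2.3

Let $\phi_{\mathfrak n}$ be the function on $\Omega\times\Delta_{\mathfrak n}$ obtained from $\phi$ by replacing $\phi_v^\circ$ with $\psi_v$ for each $v\in\mathfrak n$. It is $K$-invariant, because $\lambda_v\circ\det$ kills the part of $K$ away from $v$. Put
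$$x_{\mathfrak n}=Z_{\Delta_{\mathfrak n}}(\phi_{\mathfrak n})_f.$$
These classes are unramified outside $S$, since $X$ has good reduction there.

Let $v\notin\mathfrak n$. Summing $\phi_{\mathfrak n\cup\{v\}}$ over the $v$-coordinate gives $\phi_{\mathfrak n}$ with $\phi_v^\circ$ replaced by $\phi_v^\bullet$. Let $\Phi_v\in\Delta_{\mathfrak n}$ be the image of $\varpi$. Every element of the double coset $t_{v,i}$ acts on $\Delta_{\mathfrak n}$ by $\Phi_v^i$, so the sum equals $\sum_i(-1)^i\Phi_v^{-i}t_{v,i}\phi_{\mathfrak n}$. The norm relation follows, with
$$P_v=\sum_i(-1)^i\chi(t_{v,i})\Phi_v^{-i}.$$

The eigenvalue $\chi(t_{v,i})$ is $q_v^{i(n-i)/2}$ times the $i$-th elementary symmetric function of the Satake parameters of $\Pi_w$ or of its dual. These parameters differ from the eigenvalues of $\mathrm{Fr}_w^{\pm1}$ on $V$ by a common factor $q_v^{\pm1/2}$. Since $n$ is even, $i(n-i\pm1)/2$ is an integer. Therefore
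$$\chi(t_{v,i})\equiv\operatorname{tr}\big(\mathrm{Fr}_w^{\pm1}\mid\textstyle\bigwedge^iV\big)\pmod{q_v-1},$$
which gives the assertion on the augmentation. ∎

## 4. Descent

Assume that $\rho$ is irreducible. Put $T'=T^*(1)$ and $V'=V^*(1)$, with the pairing $\langle\ ,\ \rangle\colon T'\times T\to\mathcal O(1)$. We write $\partial$ for the coboundary of cochains. For $\Sigma\supset S$, we write $G_\Sigma$ for the Galois group of the maximal extension of $E$ unramified outside $\Sigma$.

### 4.1. Preliminaries

Let $\mathcal H\subset G_E$ be the kernel of the action on $V\oplus\mathbf Q_p(1)$. It is stable under $c$, since $V^c\cong V'$. Let $E^\dagger$ be generated over $E$ by all $p$-power roots of all elements of $E^\times$. It is an abelian extension of $E(\mu_{p^\infty})$.

**Lemma 4.1.**

1. *Restriction to $\mathcal H$ is injective on $H^1(E,V)$ and on $H^1(E,V')$. The values on $\mathcal H$ of a nonzero class span the representation.*
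2. *There is $\gamma_0\in G_{E^\dagger}$ with $\delta:=\det(\gamma_0-1\mid V)\ne0$.*

*Proof.* Let $\mathfrak g$ be the Lie algebra of $G_E/\mathcal H$, and let $\nu\colon\mathfrak g\to\mathbf Q_p$ be the cyclotomic character. The algebra $\mathfrak g$ acts faithfully and semisimply on $V\oplus\mathbf Q_p(1)$. So it is reductive, and it contains the Jordan components of its elements.

By purity $V^{\mathfrak g}=0$. Hence $H^1(\mathfrak g,V)=0$ by [HS, Theorem 10], and $H^1(G_E/\mathcal H,V)=0$ by [Laz]. This gives the injectivity. The span of the values is a subrepresentation, and the same arguments apply to $V'$. This proves part 1.

Let $\mathfrak g^\dagger\subset\ker\nu$ be the Lie algebra of the image of $G_{E^\dagger}$. By Kummer theory, $\ker\nu/\mathfrak g^\dagger$ is abelian and $\mathfrak g$ acts on it through $\nu$. But a reductive algebra acts trivially on an abelian quotient of two of its ideals. Hence $\mathfrak g^\dagger=\ker\nu$.

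Let $\mathfrak t$ be a Cartan subalgebra of $\mathfrak g\otimes\mathbf C_p$. We claim that no weight of $V\otimes_L\mathbf C_p$ has the form $a\nu$. Suppose that one does.

- By [Sen], $\mathfrak g\otimes\mathbf C_p$ contains a semisimple element whose eigenvalues are the Hodge–Tate weights. Conjugating it into $\mathfrak t$ shows that $a\in\mathbf Z$.
- Now conjugate into $\mathfrak t$ the semisimple part of the logarithm of a power of an arithmetic Frobenius, at a good place of norm $q$. This shows that some Frobenius eigenvalue on $V$ is $q^a$ times a root of unity.

This contradicts purity of weight $-1$, and the claim follows.

So some element of $\mathfrak t\cap\ker\nu$ is invertible on $V\otimes_L\mathbf C_p$. The determinant on $V$ is thus a nonzero polynomial on $\mathfrak g^\dagger$. Take $\gamma_0$ mapping to the exponential of a small element at which it does not vanish. ∎

Since $V^c\cong V'$, the determinant of $\gamma_0^c-1$ on $V$ is a unit multiple of $\delta$.

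Fix $N$ such that $p^N$ has larger valuation than $\delta$, and put $R=\mathcal O/p^N$. Let $\Sigma\supset S$ be finite. A split place $v\notin\Sigma$ is *$\Sigma$-admissible* if some Frobenius element above it acts as $\gamma_0$ on $T/p^N$, and acts trivially on
$$E\big(\mu_{p^N},(\mathcal O_{E,\Sigma}^\times)^{1/p^N}\big).$$
By Chebotarev's theorem there are infinitely many such places. They have the following properties.

**(a)** *The character $\lambda_v$ exists and vanishes on the decomposition groups above $\Sigma$.* Indeed, divide $\Gamma$ by $\mathrm U(F_\Sigma)$, by the units away from $v$, and by the principal units at $v$. The quotient is $k_v^\times/\mathrm U(\mathcal O_{F,\Sigma})$, and the image of $\mathrm U(\mathcal O_{F,\Sigma})$ consists of $p^N$-th powers.

**(b)** *The augmentation of $P_v$ is a unit multiple of $\delta$.*

**(c)** *For both places $w\mid v$, the unramified part of $H^1(E_w,T'/p^N)$ is killed by $\delta$, and the whole group is killed by $\delta^2$.* Indeed, the unramified part and the quotient by it are the cokernel and the kernel of $\mathrm{Fr}_w-1$.

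### 4.2. A reciprocity law

Let $M$ be a finite free $R$-module with an action of $G_\Sigma$, and let $M'=\operatorname{Hom}_R(M,R(1))$. Let $d\in R$. Assume that for $\gamma\in\{\gamma_0,\gamma_0^c\}$ there is an endomorphism $Q_\gamma$ of $M$ with
$$(\gamma-1)Q_\gamma=Q_\gamma(\gamma-1)=d.$$

**Proposition 4.2.** *Let $\mathbf x\in Z^1(G_\Sigma,M)$, $\mathbf y\in Z^1(G_\Sigma,M')$ and $\theta\in C^1(G_\Sigma,R(1))$ satisfy $\partial\theta=-\mathbf y\cup\mathbf x$. Suppose that for every $\Sigma$-admissible $v$ there is $u\in C^1(G_{\Sigma\cup\{v\}},M)$ such that:*

- *$\partial u=-\mathbf x\cup\lambda_v$;*
- *the local class $\mathbf y\cup u$ vanishes at every place above $\Sigma$.*

*Let $\kappa$ be a commutator of two elements of $\mathcal H$. Suppose that $\kappa$ and $\kappa^c$ act trivially on $M$ and are killed by $\mathbf x$ and $\mathbf y$. Then*
$$d^2\big(\theta(\kappa)+\theta(\kappa^c)\big)=0.$$

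The second condition on $u$ makes sense because, by (a), $u$ is locally a cocycle above $\Sigma$.

*Proof.* For $\gamma\in\{\gamma_0,\kappa\gamma_0,\gamma_0^c,\kappa^c\gamma_0^c\}$, let $Q_\gamma$ be $Q_{\gamma_0}$ or $Q_{\gamma_0^c}$ as appropriate, and put
$$\Psi(\gamma)=d\,\theta(\gamma)-\langle\mathbf y(\gamma),\gamma Q_\gamma\mathbf x(\gamma)\rangle .$$
We first show that
$$d\big(\Psi(\gamma)+\Psi(\gamma^c)\big)=0\qquad\text{for }\gamma\in\{\gamma_0,\kappa\gamma_0\}.\tag{4.1}$$

Both elements fix $E^\dagger$ and act as $\gamma_0$ on $T$. By Chebotarev's theorem, there are a $\Sigma$-admissible $v$ and a place $w$ of $\overline E$ above it whose Frobenius is $\gamma$ in a prescribed finite quotient of $G_\Sigma$. Take the quotient stable under $c$ and so large that $M,\mathbf x,\mathbf y,\theta$ factor through it. The Frobenius at $cw$ is then $\gamma^c$.

Write $\lambda=\lambda_v$. The cochain
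$$b=\mathbf y\cup u+\theta\cup\lambda$$
is a cocycle on $G_{\Sigma\cup\{v\}}$. Its local invariants vanish above $\Sigma$, by (a) and the hypothesis. They vanish outside $\Sigma\cup\{v\}$, where it is unramified. Hence
$$\operatorname{inv}_w b+\operatorname{inv}_{cw}b=0.$$

Restrict to the decomposition group at $w$, and let $t=Q_\gamma\mathbf x(\gamma)$. The unramified cocycles $d\,\mathbf x$ and $\partial t$ agree at Frobenius, so they are equal. We can write
$$d\,b=\mathbf y\cup(d\,u+t\cup\lambda)+(d\,\theta-\mathbf y\cup t)\cup\lambda,$$
and both expressions in parentheses are cocycles. The local class of $\mathbf y$ is killed by $d$, so the class of the first summand is too. The cocycle $d\,\theta-\mathbf y\cup t$ is unramified, with value $\Psi(\gamma)$ at Frobenius.

On inertia at $w$, the character $\lambda$ is the composite of the canonical map onto $\mu_{p^N}$ with an isomorphism $j_w\colon\mu_{p^N}\to\mathbf Z/p^N$. The formula for the tame symbol gives
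$$d^2\operatorname{inv}_wb=\pm j_w\big(d\,\Psi(\gamma)\big),$$
with a sign independent of the place. Conjugation by $c$ inverts roots of unity and changes the sign of $\lambda$. Therefore $j_{cw}=j_w$, and (4.1) follows.

Finally, the assumptions on $\kappa$ give $\Psi(\kappa\gamma_0)=\Psi(\gamma_0)+d\,\theta(\kappa)$, and likewise for the conjugates. Subtract the two cases of (4.1). ∎

### 4.3. A first-order deformation

Let $y\in Z^1(G_S,T')$ represent a class of $H^1_f(E,T')$. Replacing $y$ by $\delta y$, we may assume by (c) that, for every $N$, it is locally trivial modulo $p^N$ above all $S$-admissible places.

**Lemma 4.3.** *There are a finite set $\mathcal Q$ of $S$-admissible places, two distinct places $v,v'\in\mathcal Q$, and a cochain $y'\in C^1(G_{S\cup\mathcal Q},T'/p^N)$ such that*
$$\partial y'=(\lambda_v-\lambda_{v'})\cup y$$
*and $y'$ is locally a coboundary above $S$.*

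*Proof.* Let $h_1$ be the order of $H^1(G_S,T/p^N)$. Let $h_2$ be the order of $\bigoplus_{w\mid S}H^1(E_w,T'/p^N)$. Choose $\mathcal Q$ with more than $h_1h_2$ elements, and put $\Sigma=S\cup\mathcal Q$.

For $v\in\mathcal Q$, the class $\lambda_v\cup y\in H^2(G_\Sigma,T'/p^N)$ is locally trivial above $\Sigma$. By Poitou–Tate duality, the group of such classes is dual to the group of locally trivial classes in $H^1(G_\Sigma,T/p^N)$. The latter lies in $H^1(G_S,T/p^N)$, so its order is at most $h_1$.

Hence more than $h_2$ places $v$ give the same class. Fix one of them, $v_0$. For each of them choose $y_v$ with $\partial y_v=(\lambda_v-\lambda_{v_0})\cup y$. Above $S$ the $y_v$ are cocycles, and two of them have the same local classes. Take their difference. ∎

Fix these data, and put $\Sigma=S\cup\mathcal Q$ and $\lambda=\lambda_v-\lambda_{v'}$. With $\varepsilon^2=0$, define
$$M=T\otimes R[\varepsilon],\qquad M'=T'\otimes R[\varepsilon],$$
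where the Galois actions are twisted by $1+\varepsilon\lambda$ and $1-\varepsilon\lambda$ respectively. The coefficient of $\varepsilon$ in the $R[\varepsilon]$-bilinear pairing identifies $M'$ with $\operatorname{Hom}_R(M,R(1))$.

An element of $R[\varepsilon]$ whose constant term is a unit multiple of $\delta$ divides $\delta^2$. Using adjugate matrices, we may therefore take $d=\delta^2$ in §4.2.

Apply Shapiro's lemma to $x_{\{v,v'\}}$, followed by the homomorphism $1+\varepsilon\lambda\colon\mathcal O[\Delta_{\{v,v'\}}]\to R[\varepsilon]$. We obtain a cocycle $\tilde x\in Z^1(G_\Sigma,M)$. By (b), its class modulo $\varepsilon$ is a unit multiple of $\delta^2x$. By Lemma 4.3, $y+\varepsilon y'$ is a cocycle with values in $M'$. Put
$$\mathbf x=\delta^2\tilde x,\qquad\mathbf y=\delta^4(y+\varepsilon y').$$

**Lemma 4.4.** *Each of the pairs $(\mathbf x,\mathbf y)$ and $(\mathbf x,\varepsilon\mathbf y)$ satisfies the hypotheses of Proposition 4.2, for a suitable $\theta$.*

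*Proof.* We treat $\mathbf y$; the same argument applies to $\varepsilon\mathbf y$.

Above $\mathcal Q$, the local $H^1$ of $M'$ is killed by $\delta^4$, by (c). So $\mathbf y$ is locally trivial there.

At $w\mid S$, all the tame characters vanish. The local class of $\mathbf x$ comes from $H^1_f(E_w,T)\otimes R[\varepsilon]$, and that of $\mathbf y$ comes from $H^1_f(E_w,T')\otimes R[\varepsilon]$. These two groups are orthogonal.

Thus $\mathbf y\cup\mathbf x$ is locally trivial above $\Sigma$. Since $\operatorname{Pic}\mathcal O_{E,\Sigma}=0$, it vanishes in $H^2(G_\Sigma,R(1))$. This gives $\theta$.

Now let $v''$ be $\Sigma$-admissible. The class $x_{\{v,v',v''\}}$ gives a class with values in $M\otimes_RR[\Delta_{\{v''\}}]$ that lifts $P_{v''}\tilde x$. By (b), the image of $P_{v''}$ in $R[\varepsilon]$ divides $\delta^2$. So a multiple of this class lifts $\mathbf x$.

Represent that multiple by a cocycle lifting the cocycle $\mathbf x$, and reduce modulo the square of the augmentation ideal. Its linear term is a cochain $\mathbf x'$ with $\partial\mathbf x'=-\lambda_{v''}\cup\mathbf x$. At $w\mid S$, the class of $\mathbf x'$ again comes from $H^1_f(E_w,T)\otimes R[\varepsilon]$.

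Put $u(g)=\lambda_{v''}(g)\mathbf x(g)-\mathbf x'(g)$. The coboundary of the first term is $-\lambda_{v''}\cup\mathbf x-\mathbf x\cup\lambda_{v''}$, so $\partial u=-\mathbf x\cup\lambda_{v''}$. Above $\Sigma$ we have $u=-\mathbf x'$ by (a), and so $\mathbf y\cup u$ is locally trivial there. ∎

### 4.4. Proof of Proposition 2.4

For $\sigma,\tau\in\mathcal H$, put
$$\beta(\sigma,\tau)=\langle y(\sigma),x(\tau)\rangle,\qquad\beta^\pm(\sigma,\tau)=\beta(\sigma,\tau)\pm\beta(\tau,\sigma).$$
These functions do not depend on $N$. We claim that
$$\delta^{12}\big(\beta^-(\sigma^c,\tau^c)+\beta^-(\sigma,\tau)\big)\equiv0,\qquad
\delta^{12}\big(\beta^+(\sigma^c,\tau^c)-\beta^+(\sigma,\tau)\big)\equiv0\pmod{p^N}.\tag{4.2}$$

Choose an inertia element $g$ above $v$ with $\lambda(g)=1$. Both $g$ and $g^c$ are trivial in $G_S$. Multiplying $\sigma$ and $\tau$ by powers of $g$ therefore does not change (4.2). So we may assume that they lie in $\mathcal H_0=\mathcal H\cap\ker\lambda$.

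The group $\mathcal H_0$ is stable under $c$ and acts trivially on $M$ and $M'$. On it, $\mathbf x$ and $\mathbf y$ are homomorphisms, and
$$\theta(\sigma\tau)=\theta(\sigma)+\theta(\tau)+\langle\mathbf y(\sigma),\mathbf x(\tau)\rangle.$$
Consequently the commutator $\kappa=\sigma\tau\sigma^{-1}\tau^{-1}$ satisfies the assumptions of Proposition 4.2, and
$$\theta(\kappa)=\langle\mathbf y(\sigma),\mathbf x(\tau)\rangle-\langle\mathbf y(\tau),\mathbf x(\sigma)\rangle.\tag{4.3}$$

First use the pair $(\mathbf x,\varepsilon\mathbf y)$. The right side of (4.3) becomes $a\delta^8\beta^-(\sigma,\tau)$, for a unit $a$ independent of $\sigma$ and $\tau$. Proposition 4.2 gives the first congruence.

Next use the pair $(\mathbf x,\mathbf y)$, and replace $\sigma$ by $\sigma_1=g\sigma g^{-1}\sigma^{-1}\in\mathcal H_0$. The element $g$ acts by $1+\varepsilon$ on $M$ and by $1-\varepsilon$ on $M'$. Hence
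$$\mathbf x(\sigma_1)=\varepsilon\mathbf x(\sigma),\qquad\mathbf y(\sigma_1)=-\varepsilon\mathbf y(\sigma).$$
For the commutator $\kappa$ of $\sigma_1$ and $\tau$, we get $\theta(\kappa)=-a\delta^8\beta^+(\sigma,\tau)$. Since $\lambda(g^c)=-1$, we also get $\theta(\kappa^c)=a\delta^8\beta^+(\sigma^c,\tau^c)$. Proposition 4.2 gives the second congruence.

Now let $N\to\infty$ in (4.2) and add the two identities. The result is $\beta(\sigma^c,\tau^c)=\beta(\tau,\sigma)$, which is (1.1).

By Lemma 4.1, the vectors $x(\tau^c)$ span $V$. So (1.1) shows that every linear relation among the vectors $x(\sigma)$ also holds among the vectors $y(\sigma^c)$. There is thus a linear map $A_y\colon V\to(V')^c$ with
$$y(\sigma^c)=A_y\,x(\sigma)\qquad(\sigma\in\mathcal H).$$
It is $G_E$-equivariant, because both homomorphisms on $\mathcal H$ are. By Lemma 4.1 it determines the class of $y$ in $H^1(E,V')$.

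Every class of $H^1_f(E,V')$ has a nonzero multiple represented by such a $y$. We have therefore embedded $H^1_f(E,V')$ in $\operatorname{Hom}_{G_E}(V,(V')^c)$, which is a line by Schur's lemma. Finally $H^1_f(E,V)\cong H^1_f(E,V')$ by conjugation, and $x\ne0$. ∎

## 5. Heights

Assume Hypothesis 1.1. We use the following consequence.

> $(*)$ Let $N'$ be a subquotient of the mixed Hodge structure $N_\tau$. For every prime $\ell$, a sufficiently small open subgroup of $G_E$ acts on $N'\otimes\mathbf Q_\ell$, and its fixed vectors are the $\mathbf Q_\ell$-span of the Hodge classes of $N'$.

Indeed, such a subgroup is Zariski dense in the base change of the Mumford–Tate group, whose fixed vectors are the Hodge classes.

Put $H=H^{2r-1}(X)(r)$. It has weight $-1$, so it has no Hodge classes and no vectors fixed by an open subgroup. Recall also that, with coefficients of characteristic zero, restriction to an open subgroup is injective on Galois cohomology.

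### 5.1. Proof of Theorem B, part 1

The cohomology of the complement of the supports of the $z_i$ gives an extension
$$0\to H\to N'\to\mathbf Q^k\to0.$$
In each realisation, its connecting map sends the $i$-th basis vector to the Abel–Jacobi class of $z_i$ [Jan, §9].

The Hodge classes of $N'$ therefore map isomorphically onto the rational relations among the complex classes. The fixed vectors of the $p$-adic realisation map isomorphically onto the relations among the $p$-adic classes. Apply $(*)$. ∎

### 5.2. Local indices

Let $k$ be a number field containing the coefficients of $z$ and $z'$. By the moving lemma, we may assume that their supports $|z|$ and $|z'|$ are disjoint. Start from
$$H^{2r-1}(X\setminus|z|,\,|z'|)(r)\otimes k,$$
pull back along the class of $z$, and push out along the trace of $z'$. The result is the biextension $B$, with graded pieces $k(1)$, $H\otimes k$ and $k$. The extension $B/k(1)$ represents the Abel–Jacobi class of $z$.

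Suppose that $B/k(1)$ splits in every realisation. The splittings are unique, and their inverse images in $B$ are extensions of $k$ by $k(1)$. Denote their classes by
$$e_\tau\in\mathbf C^\times\otimes k,\qquad e_{\ell'}\in H^1(E,\mathbf Q_{\ell'}(1))\otimes k,$$
where $\tau$ is a complex embedding and $\ell'$ is any prime.

We use the known description of the local indices in terms of $B$: see [Hai, §3] at the archimedean places, and [Sch] and [LL, Appendix B] at the finite places. With the normalised absolute values, and up to one overall sign, the contribution of a place $u$ to $\langle z,z'\rangle$ is:

- $-\log|e_\tau|_u$, if $u$ is archimedean and induced by $\tau$;
- $\operatorname{ord}_u(e_\ell)\log q_u$, if $u$ is finite and $u\nmid\ell$;
- $\operatorname{ord}_u(e_{\ell'})\log q_u$ for any $\ell'\neq\ell$, if $u\mid\ell$.

In the last case the index is an intersection number on a smooth model, which the $\ell'$-adic realisation computes.

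### 5.3. Proof of Theorem B, part 2

Write $z=\sum a_iz_i$ with $a_i\in k$ and $z_i\in\mathrm{Ch}^r(X)^{\langle\ell\rangle}$. By part 1, the space of relations among the classes of the $z_i$ is defined over $\mathbf Q$ and is the same in every realisation. The vector $(a_i)$ is a relation after one embedding $k\to\overline{\mathbf Q}_p$, so it is a $k$-linear combination of rational relations. Hence $B/k(1)$ splits in every realisation. By $(*)$ and uniqueness, the splittings correspond under the comparison isomorphisms.

Let $S_0$ be a finite set of places of $E$, containing those above $\ell$, outside which the $\ell$-adic realisation of $B$ is unramified. Let $\alpha_1,\dots,\alpha_s\in\mathcal O_{E,S_0}^\times$ be a basis modulo torsion. By Kummer theory, we can write uniquely
$$e_\ell=\sum_{i=1}^s\alpha_i\otimes b_i,\qquad b_i\in k\otimes\mathbf Q_\ell.$$

Fix $\tau$. The Kummer motive $H^1(\mathbf G_m,\{1,\alpha_i\})(1)$ is an extension of $\mathbf Q$ by $\mathbf Q(1)$, with class $\alpha_i$ in every realisation. Tensor these motives with $k$, add the extension defining $e_\tau$, and push out along the sum map $k(1)^{s+1}\to k(1)$. We obtain a mixed Hodge structure
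$$0\to k(1)\to N'\to k^{s+1}\to0$$
to which $(*)$ applies.

The fixed vectors of $N'\otimes\mathbf Q_\ell$ are the relations among $e_\ell,\alpha_1,\dots,\alpha_s$. They form the free $k\otimes\mathbf Q_\ell$-module generated by
$$(1,-b_1,\dots,-b_s).$$
The Hodge classes of $N'$ are the $k$-linear relations among $e_\tau,\tau(\alpha_1),\dots,\tau(\alpha_s)$. By $(*)$, they form a $k$-line that spans the same module. It follows that all the $b_i$ lie in $k$. Setting
$$\alpha=\sum_i\alpha_i\otimes b_i\in E^\times\otimes k,$$
we have $e_\ell=\alpha$ and $e_\tau=\tau(\alpha)$.

The element $\alpha$ is determined by $e_\ell$, so it does not depend on $\tau$. Applying $(*)$ to the same Hodge class at a prime $\ell'$ gives $e_{\ell'}=\alpha$. By §5.2 and the product formula,
$$\langle z,z'\rangle=\pm\sum_u\log|\alpha|_u=0.\qquad∎$$

**Remark 5.1.** The cycles $z$ and $z'$ in the proof of Theorem A do not depend on $p$ or $\iota$. For a given $\pi$, Hypothesis 1.1 is therefore needed for a single $N$. It is the sum of the cohomology groups of open subsets and pairs used in §§5.1–5.2 and of finitely many Kummer and Tate motives.
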